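\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\LL{{\mathcal L}}
\newcommand\SSS{{\mathcal S}}
\newcommand\GG{{\mathcal G}}
\newcommand\TT{{\mathcal T}}
\newcommand\g{{\mathfrak g}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}

\title{On redundant generation in $p$-adic groups of higher rank}
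\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a simple $p$-adic group of rank at least two is the target
of an open set of dense representations of the free group $F_n$,
$n\ge3$, which are discrete and faithful on every proper free factor.
Hence $\Aut(F_n)$ does not act ergodically on the dense
representations, and the $p$-adic analogue of Wiegold's conjecture,
which holds almost everywhere for $\SL_2$, fails in every group of higher
rank. For most of these groups we also find an open set of characters of
a closed surface group on which the mapping class group acts properly
discontinuously.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a topological group. A homomorphism $\rho:F_n\to G$ is
\emph{dense} if its image is dense, and \emph{redundant} if the image of
some proper free factor is already dense. For a finite simple group $G$
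and $n\ge3$, Wiegold's conjecture amounts to the statement that every
epimorphism is redundant. One can ask the same question, for all or for
almost all dense representations, in other classes of simple groups. The
surveys of Lubotzky \cite{Lub} and Gelander \cite{Gel} describe this
circle of problems.

For a simple group over a local field of characteristic zero, Gelander
and Minsky \cite{GM} proved that $\Aut(F_n)$ acts minimally and
ergodically on the open set of redundant representations. So the action
on all dense representations is ergodic exactly when almost every one of
them is redundant. This fails for $\PSL_2(\C)$, because of Minsky's
primitive-stable representations \cite{Min}. Over non-archimedean fields
the known results point the other way. Glasner \cite{Gla} proved
ergodicity for $\SL_2$ and for automorphism groups of trees. Glasner and
Levinson-Sela \cite{GL} have recently shown that in $\PSL_2(\Q_p)$
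\emph{every} dense representation with torsion-free image is redundant.
As far as we know, the question has remained undecided for every simple
$p$-adic group of higher rank.

We answer it for all of them. Throughout, $k$ is a finite extension of
$\Q_p$, and $G$ is the group of $k$-points of a simply connected,
absolutely almost simple $k$-group. Rank and type refer to the relative
root system.

\begin{theorem}\label{main}
Suppose that $G$ has rank at least $2$, and let $n\ge3$. There is a
nonempty open set $\Omega\subset\Hom(F_n,G)$, invariant under
$\Aut(F_n)$ and under conjugation, such that
\begin{enumerate}
\item every $\rho\in\Omega$ is dense;
\item every $\rho\in\Omega$ is discrete and faithful on every proper
free factor of $F_n$;
\item $\Out(F_n)$ acts properly discontinuously on $\Omega/G$.
\end{enumerate}
\end{theorem}

Thus $\Omega$ and the redundant set are disjoint invariant open sets, and
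the action of $\Aut(F_n)$ on dense representations is neither ergodic nor
topologically transitive. The hypothesis on the rank is sharp. A group of
rank one acts properly on a tree, and Weidmann's theorem \cite{Wei} then
shows that each dense representation sends some primitive element into a
compact subgroup, so that (2) fails.

The method also applies to a closed surface $\Sigma$. Here there is no
$p$-adic Teichm\"uller space to start from: $\pi_1(\Sigma)$ has no Anosov
representation in $G$, since its boundary is connected and the flag
varieties of $G$ are totally disconnected.

\begin{theorem}\label{surface}
Suppose that $G$ has rank at least $2$ and is not of type $A_2$ or $G_2$.
Let $\Sigma$ be a closed orientable surface of genus at least $2$. Then
$\Mod(\Sigma)$ acts properly discontinuously on a nonempty invariant
open subset of $\Hom(\pi_1(\Sigma),G)/G$.
\end{theorem}

The guiding idea is Minsky's. By a lemma of Whitehead, certain words
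never occur in primitive elements, so a representation may degenerate
along those words and still be uniformly hyperbolic along all primitive
elements. Minsky produces the degeneration with a cusp. Cusps are not
available to us, and in Section \ref{sec:constructions} we give two
substitutes. One kills a long word in a subgroup of index two. The other,
needed in types $A_2$ and $G_2$, is a degeneration in $\SL_3$ which
produces an element of order three.

\subsubsection*{Attributions}
Blocking words, the proof of proper discontinuity, and the use of Otal's
lemma come from \cite{Min}. Primitive stability in real Lie groups of
higher rank was studied in \cite{GGKW,KK,Wang}. The idea of inducing from
a finite cover is due to Tholozan and Wang \cite{TW}, who used it to find
non-discrete simple Anosov representations of surface groups in
$\SL_d(\C)$, $d\ge4$. Section \ref{sec:dominated} adapts the theory of
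dominated sequences \cite{BG,BPS} to the ultrametric setting, and Lemma
\ref{chain} is a version of the avalanche principle \cite{GS}.

\section{Background and notation}

Every finite-dimensional $k$-vector space is given the maximum norm in
some basis, and linear maps are given the operator norm. For $g\ne0$ put
\[
\gap(g)=\|\Lambda^2g\|/\|g\|^2 .
\]
This is the ratio of the second singular value to the first. By the Smith
normal form, $g=r+e$, where $r$ has rank one, $\|r\|=\|g\|$ and
$\|e\|\le\gap(g)\|g\|$. The symbols $\lesssim$ and $\asymp$ denote
inequality and equality up to bounded factors.

An action of $\Out(F_n)$ or $\Mod(\Sigma)$ on $\Omega/G$ is
\emph{properly discontinuous} if each compact set meets only finitely
many of its translates.

\subsubsection*{Blocking words}
Fix a basis $x_1,\dots,x_n$ of $F_n$. An element is \emph{separable} if
it lies in a proper free factor. Let $\SSS$ be the set of all subwords of
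powers of cyclically reduced separable elements. It is closed under
taking subwords and inverses. A reduced word is \emph{blocking} if it is
not in $\SSS$.

The Whitehead graph of a cyclically reduced word has vertices
$x_i^{\pm1}$, and an edge from $x$ to $y^{-1}$ for each cyclic subword
$xy$. For a separable element this graph is disconnected or has a cut
vertex (Whitehead \cite{Wh}; see Stallings \cite{St}). We need one
consequence.

\begin{lemma}\label{blocking}
If $y_1,\dots,y_n$ are the letters $x_i$ in some order, or the letters
$x_i^{-1}$ in some order, then $y_1^2y_2^2\cdots y_n^2y_1$ is blocking.
\end{lemma}

\begin{proof}
The subwords $y_iy_i$ and $y_iy_{i+1}$, with indices modulo $n$, give a
cycle through all $2n$ vertices of the Whitehead graph.
\end{proof}

\subsubsection*{Two subgroups of $G$}
Suppose that $G$ has rank at least $2$. By Borel and Tits
\cite[Th\'eor\`eme 7.2]{BT}, it has a split subgroup which contains a
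maximal split torus, and whose root system $\Phi$ consists of the
non-multipliable relative roots. In a simply laced system all roots are
called long.

\begin{lemma}\label{A2}
If $G$ has type $A_2$ or $G_2$, there are a homomorphism
$j:\SL_3(k)\to G$, a $k$-rational representation $W$ of $G$ and an
integer $m\ge1$ such that, in $W$,
\[
\|j(h)\|\asymp\bigl(\|h\|\,\|h^{-1}\|\bigr)^m,\qquad
\gap(j(h))\lesssim\max\bigl(\gap(h),\gap(h^{-1})\bigr).
\]
\end{lemma}

\begin{proof}
The long roots form a system of type $A_2$, which gives $j$. By the
Cartan decomposition we may assume $h=\operatorname{diag}(t_1,t_2,t_3)$
with $|t_1|\ge|t_2|\ge|t_3|$. The eigenvalues of $j(h)$ on the Lie
algebra $\g$ are among $t_a/t_b$ and $t_a^{\pm1}$. Each of these
characters, other than $t_1/t_3$, has absolute value at most
\[
|t_1/t_3|\,\max\bigl(|t_2/t_1|,|t_3/t_2|\bigr).
\]
Take $W=\Lambda^m\g$, where $m$ is the dimension of the root space of
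$t_1/t_3$.
\end{proof}

\begin{lemma}\label{wreath}
If $G$ is not of type $A_2$ or $G_2$, there are a homomorphism
$j:\SL_2(k)\wr\Z/2\to G$, a $k$-rational representation $W$ of $G$ and an
integer $m\ge1$ with the following property. If $h$ has coordinates
$h_1,h_2\in\SL_2(k)$, then, in $W$,
\[
\|j(h)\|\asymp\bigl(\|h_1\|\,\|h_2\|\bigr)^m,\qquad
\gap(j(h))\lesssim 1/\min\bigl(\|h_1\|,\|h_2\|\bigr).
\]
\end{lemma}

\begin{proof}
The system $\Phi$ contains $B_2$, or is simply laced and contains $A_3$.
The groups $\Sp_4$ and $\SL_4$ both contain $\SL_2\wr\Z/2$, with the two
factors corresponding to orthogonal long roots $\beta_1,\beta_2$. This
gives $j$.

By Tits \cite{Ti}, for some $r\ge1$ there is an irreducible
$k$-representation $W$ in which $\chi=r(\beta_1+\beta_2)$ is a restricted
weight of multiplicity one, and every restricted weight $\mu$ lies in the
convex hull of the Weyl orbit of $\chi$. Two non-proportional long roots
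have Cartan integer $0$ or $\pm1$. Hence
$\langle\chi,\beta^\vee\rangle\le2r$ for every long root $\beta$, and so
$\langle\mu,\beta_i^\vee\rangle\le2r$ for $i=1,2$. If equality holds for
both $i$, then $\mu-\chi$ is orthogonal to $\chi$, and $|\mu|\le|\chi|$
forces $\mu=\chi$. Now use the Cartan decomposition in each factor, and
put $m=2r$.
\end{proof}

For the rest of the paper $W$ is the representation given by one of these
two lemmas.

\section{Dominated representations}\label{sec:dominated}

Let $X$ be a finite alphabet, and $\LL$ a set of words closed under
taking subwords. A map $\rho:X\to\End(V)$ extends multiplicatively to
words. It will be important to allow singular matrices.

\begin{definition}
The map $\rho$ is \emph{dominated on $\LL$} if $\rho(w)\ne0$ for all
$w\in\LL$, and there are constants $\epsilon,c,C>0$ such that
\begin{align}
\|\rho(uv)\|&\ge\epsilon\,\|\rho(u)\|\,\|\rho(v)\|
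 &&\text{whenever }uv\in\LL,\label{D1}\\
\gap(\rho(w))&\le Ce^{-c|w|}&&\text{whenever }w\in\LL.\label{D2}
\end{align}
A homomorphism to $G$, from a group with symmetric generating set $X$, is
dominated on $\LL$ if the resulting action on $W$ is.
\end{definition}

The condition is unchanged if each $\rho(x)$ is multiplied by a nonzero
scalar. Its basic properties rest on an exact formula for the norm of a
product.

\begin{lemma}\label{chain}
Let $g_1,\dots,g_m$ be nonzero endomorphisms, and put
$\epsilon_i=\|g_ig_{i+1}\|/(\|g_i\|\,\|g_{i+1}\|)$. Suppose that
$\epsilon_i\ge\epsilon$ and $\gap(g_i)\le\delta<\epsilon^2\le1$ for all
$i$. Then
\[
\|g_1\cdots g_m\|=\prod_{i\le m}\|g_i\|\prod_{i<m}\epsilon_i,
\qquad
\gap(g_1\cdots g_m)\le(\delta/\epsilon^2)^m .
\]
\end{lemma}

\begin{proof}
Rescale so that $\|g_i\|=1$, and write $g_i=r_i+e_i$ with $r_i$ of rank
one and $\|e_i\|\le\delta$. Then $\|r_ir_{i+1}\|=\epsilon_i$. As the
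$r_i$ have rank one, a product $r_a\cdots r_b$ has norm
$\epsilon_a\cdots\epsilon_{b-1}$. Expand $g_1\cdots g_m$. A term
containing $t\ge1$ of the $e_i$ has norm at most
$(\delta/\epsilon^2)^t\prod\epsilon_i$, so it is strictly smaller than
the term $r_1\cdots r_m$. This proves the equality. The inequality
follows from $\|\Lambda^2(g_1\cdots g_m)\|\le\delta^m$.
\end{proof}

\begin{lemma}\label{basics}
Let $\rho$ be dominated on $\LL$.
\begin{enumerate}
\item Every $\rho'$ close enough to $\rho$ is dominated on $\LL$, and
$\|\rho'(w)\|=\|\rho(w)\|$ for all $w\in\LL$.
\item If $\rho$ takes values in $\SL(V)$, there are $c',C'>0$ with
$\log\|\rho(w)\|\ge c'|w|-C'$ for all $w\in\LL$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\epsilon\le1$. Put $\delta=\epsilon^2/2$ and choose $N$
with $Ce^{-cN}\le\delta$. The norm is locally constant away from $0$. So
for $\rho'$ close to $\rho$ we have $\|\rho'(w)\|=\|\rho(w)\|$ for all
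$w\in\LL$ with $|w|<4N$, and $\gap(\rho'(w))\le\delta$ for all $w\in\LL$
with $N\le|w|<2N$. Cut any $w\in\LL$ of length at least $N$ into $m$
blocks with lengths in $[N,2N)$. Lemma \ref{chain} gives the same value
for $\|\rho'(w)\|$ and $\|\rho(w)\|$, and gives
$\gap(\rho'(w))\le2^{-m}$. This proves (1).

Part (2) follows from \eqref{D2}, because $\gap(g)\ge\|g\|^{-\dim V}$
when $\det g=1$.
\end{proof}

For a representation $\rho$ in $G$, let $\ell_\rho(w)$ be the logarithm
of the spectral radius of $\rho(w)$ on $W$. For $w\in F_n$ let $\|w\|$ be
the cyclically reduced length.

\begin{proposition}\label{proper}
Let $U\subset\Hom(F_n,G)$ be an open set of representations dominated on
$\SSS$, and let $\Omega$ be its saturation under $\Aut(F_n)$ and
conjugation. Then $\Omega$ has properties (2) and (3) of Theorem
\ref{main}.
\end{proposition}

\begin{proof}
Apply Lemma \ref{basics} to the powers of a cyclically reduced separable
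element. We find that each point of $U$ has a neighborhood on which
\begin{equation}\label{length}
A^{-1}\|w\|\le\ell_\rho(w)\le A\|w\|\qquad\text{for all separable }w,
\end{equation}
with a fixed constant $A$. An automorphism preserves separability and
changes $\|w\|$ by a bounded factor. Hence \eqref{length} holds, with a
uniform constant, on each compact subset $K$ of $\Omega/G$.

In particular no nontrivial separable element is sent into a compact
subgroup. Since $G$ has compact open subgroups, this gives (2).

If $\rho$ and $\rho\circ\phi$ both lie over $K$, then
$\|\phi(w)\|\le A^2\|w\|$ for every primitive $w$. By
\cite[Lemma 3.4]{Min}, only finitely many outer automorphisms satisfy
such an inequality. This gives (3).
\end{proof}

To obtain dense representations it is enough to find a relation.

\begin{proposition}\label{dense}
If some non-injective $\rho_0:F_n\to G$ is dominated on $\SSS$, then
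there is a nonempty open set of dense representations dominated on
$\SSS$.
\end{proposition}

\begin{proof}
Regard $G$ as a group over $\Q_p$ by restriction of scalars. Its Lie
algebra $\g$ is simple over $\Q_p$. Fix $u\ne1$ in $\ker\rho_0$. Choose
a neighborhood $U_0$ of $\rho_0$ in which every $\rho$ is dominated on
$\SSS$, and $\rho(u)$ lies in a compact open subgroup on which the
logarithm is defined and injective.

Consider two conditions on $\rho$: that $\rho(u)\ne1$, and that
$\Ad\rho(F_n)$ spans the same $\Q_p$-algebra as $\Ad G$. Both are Zariski
open. The first can be satisfied because $G$ contains free groups. The
second can be satisfied because $\g$ is generated by two elements
\cite{Ku}, and the exponentials of small multiples of these generate a
subgroup with open closure. So some $\rho_1\in U_0$ satisfies both.

As $\g$ is simple, the vectors $\Ad\rho_1(w)\log\rho_1(u)$, for $w$ in
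some finite set, span $\g$ over $\Q_p$. The same holds for every $\rho$
near $\rho_1$. For such $\rho$ the closure of $\rho(F_n)$ is a $p$-adic
Lie subgroup with Lie algebra $\g$, so it is open. It is unbounded by
Lemma \ref{basics}(2). By a theorem of Tits (see Prasad \cite{Pr}), $G$
has no proper unbounded open subgroup. Hence $\rho$ is dense.
\end{proof}

\section{Blocking words and non-faithful dominated representations}
\label{sec:constructions}

The work of this section is to prove the following.

\begin{theorem}\label{example}
If $G$ has rank at least $2$ and $n\ge3$, there is a non-injective
representation $F_n\to G$ which is dominated on $\SSS$.
\end{theorem}

\subsection*{Induction from a double cover}
We first treat the groups of Lemma \ref{wreath}. The next lemma will be
used again for surfaces.

\begin{lemma}\label{induce}
Suppose $G$ is not of type $A_2$ or $G_2$. Let $\Gamma$ be a group with
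finite symmetric generating set $X$, and $\Gamma'$ a subgroup of index
two. Let $\varphi$ be a homomorphism from $\Gamma'$ to a free group $F$,
acting freely and cocompactly on a tree $\TT$. Suppose that some
$\varphi$-equivariant map from the Cayley graph of $\Gamma$ to $\TT$
takes all paths with labels in $\LL$ to uniform quasi-geodesics.

Then there is a representation $\Gamma\to G$, dominated on $\LL$, whose
kernel contains the intersection of the two $\Gamma$-conjugates of
$\ker\varphi$.
\end{lemma}

\begin{proof}
Embed $F$ in $\SL_2(k)$ as a Schottky group, so that $\TT$ maps by an
equivariant quasi-isometric embedding to the Bruhat--Tits tree. Let
$\sigma:\Gamma'\to\SL_2(k)$ be the resulting representation. Choose coset
representatives $a_1,a_2$, and let $\Gamma\to\SL_2(k)\wr\Z/2$ be the
induced homomorphism. Its coordinates are
$h_i(w)=\sigma(a_iwa_{i'}^{-1})$, where $\Gamma'a_iw=\Gamma'a_{i'}$.

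Up to a fixed factor and a bounded error, $\log\|h_i(w)\|$ is the
distance in the Bruhat--Tits tree between the images of $a_i$ and $a_iw$.
Along a quasi-geodesic in a tree, distance grows linearly and is additive
up to a bounded error. Hence, on $\LL$, each $\|h_i(w)\|$ grows
exponentially in $|w|$, and the product $\|h_1(w)\|\,\|h_2(w)\|$ is
multiplicative up to a bounded factor. Compose with the map $j$ of Lemma
\ref{wreath}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example} outside types $A_2$ and $G_2$]
Let $Y$ be the double cover of the rose, with vertices $0$ and $1$, in
which $x_1$ exchanges the vertices and the other letters lift to loops.
Let $e$ be the loop labeled $x_n$ at the vertex $1$. Put
\[
b=x_1^2x_2^2\cdots x_n^2,\qquad \omega=x_1\,(b^5x_2)^{100}\,b\,x_1 .
\]
The word $\omega$ lifts to a closed path at $1$ which avoids $e$. Let
$\varphi$ be induced by the retraction $Y\to Y\smallsetminus e$ that
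sends $e$ to this path.

We need two properties of $\omega$. First, each of its subwords of length
$B=8n$ contains $bx_1$, and so is blocking by Lemma \ref{blocking}.
Second, a subword having a period at most $B$ cannot contain $b^5x_2$.
Indeed, by the theorem of Fine and Wilf, such a subword containing $b^5$
must be a subword of a power of $b$. So these periodic subwords have
length less than $3(10n+1)$.

Write a path in $Y$ with label in $\SSS$ as
$p_0e^{\pm1}p_1e^{\pm1}\cdots p_m$, where the $p_a$ avoid $e$. Its image
is $p_0\omega^{\pm1}p_1\omega^{\pm1}\cdots p_m$. By the first property,
fewer than $B$ letters cancel between $p_a$ and either of its neighbors.

If $p_a$ cancels entirely, its two neighbors may go on to cancel against
each other. They then have opposite signs, since $\omega$ is a positive
word, and $p_a$ is nontrivial, since the original path is reduced. So the
cancelling part is a subword of $\omega$ which occurs again at a nonzero
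shift of less than $B$. By the second property its length is less than
$3(10n+1)$.

Since $|\omega|>1000n$, at least half of each copy of $\omega^{\pm1}$
survives, and each $p_a$ loses fewer than $2B$ letters. The same holds
for every subpath, so the hypothesis of Lemma \ref{induce} is satisfied.
The two conjugates of $\ker\varphi$ are nontrivial normal subgroups of
the free group $\pi_1(Y)$, so their intersection is nontrivial.
\end{proof}

\subsection*{A degeneration in $\SL_3$}
Since $\SSS$ is closed under inversion, Lemma \ref{A2} shows that a
representation in $\SL_3(k)$ which is dominated on $\SSS$ in $V=k^3$
gives one in $G$ which is dominated on $\SSS$. So in types $A_2$ and
$G_2$ it suffices to work in $V$.

We will build a singular model in which the generators have rank one and
their inverses have rank two, and in which exactly two products, both
blocked, vanish. Perturbing the model will make two traces vanish.

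Write $y_i=x_i^{-1}$, and call a word in the $y_i$ \emph{negative}. By
Lemma \ref{blocking}, the words
\[
v_1=y_1^2y_2^2\cdots y_n^2\,y_1,\qquad
v_2=y_2^2\cdots y_n^2\,y_1^2\,y_2
\]
are blocking.

\subsubsection*{The configuration}
Choose planes $L_i=\ker f_i$ in $V$, $1\le i\le n$, no three of which
contain a common line. Choose nonzero vectors
\[
q_1\in L_1\cap L_2,\qquad q_2\in L_2\cap L_3,
\]
and for $i\ge3$ a vector $q_i\in L_i$ lying on no other $L_j$. Then
choose vectors $p_1,\dots,p_n$ in general position, and normalize so that
$f_i(p_i)=1$. Let
\[
R_i(v)=f_i(v)\,p_i,\qquad \pi_i=1-R_i:V\to L_i .
\]
General position ensures that all $f_i(p_j)$ are nonzero, and that for
each $i$ the $2n-1$ points
\[
[\pi_iq_j]\quad(1\le j\le n),\qquad[\pi_ip_j]\quad(j\ne i)
\]
of $\PP(L_i)$ are distinct. Choose a basis $q_i,q_i'$ of $L_i$, and a
basis $g_i,g_i'$ of its dual such that $g_i$ vanishes at none of these
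points.

For parameters $s\in k$ and $t=(t_1,t_2)\in k^2$, and with $t_i=0$ for
$i\ge3$, define $A_i\in\End(L_i)$ and $S_i\in\End(V)$ by
\[
A_i(v)=g_i(v)\,(q_i+t_iq_i')+s\,g_i'(v)\,q_i',\qquad S_i=A_i\pi_i .
\]
The map $A_i$ is invertible when $s\ne0$. For a negative word
$w=y_{i_1}\cdots y_{i_m}$, put $S(w)=S_{i_1}\cdots S_{i_m}$.

Consider the polynomials
\[
E_1=f_2(S(v_1)p_3),\qquad E_2=f_3(S(v_2)p_3).
\]
When $s=0$, the function $E_a$ is $t_a$ times a function which is nonzero
at $t=0$. By the implicit function theorem, for each small $s$ the map
$t\mapsto(E_1,E_2)$ has a nondegenerate zero $t^0$, which tends to $0$
with $s$.

Choose compact neighborhoods $D_j$ of $[q_j]$ in $\PP(L_j)$, small enough
for the following to hold.
\begin{itemize}
\item For each $i$, the map $\pi_i$ takes the sets $D_1,\dots,D_n$ and
the points $[p_j]$, $j\ne i$, to pairwise disjoint sets on which
$g_i\ne0$.
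\item For $i\ne j$, the set $D_j$ meets $\PP(L_i)$ only if $(j,i)$ is
$(1,2)$ or $(2,3)$. The intersection is then the single point $[q_j]$.
\end{itemize}

At $(s,t)=0$ the maps $S_i$ have rank one, and the products $S_iS_j$, and
$S_iR_j$ for $j\ne i$, are nonzero. We now fix $s\ne0$ small, and take
$t=t^0$, so that two things hold. First, $S_i$ maps each $D_j$, and each
$[p_j]$ with $j\ne i$, into $D_i$. Second, Lemma \ref{chain} applies to
any sequence of the $S_i$, possibly followed by one $R_j$ whose index
differs from the preceding one. It follows that $S$ is dominated on the
set of all negative words, and that
\begin{equation}\label{vector}
\|S(w)p_j\|\asymp\|S(w)\|\qquad\text{if $w$ does not end with }y_j .
\end{equation}

\begin{lemma}\label{tangency}
Let $w$ be a negative word, possibly empty, such that $x_iwx_j$ is
reduced.
\begin{enumerate}
\item $f_i(S(w)p_j)=0$ only if $x_iwx_j$ is $x_2v_1x_3$ or $x_3v_2x_3$.
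\item $|f_i(S(w)p_j)|\asymp\|S(w)\|$, uniformly for $w\in\SSS$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case of empty $w$ is clear. Otherwise let $y_l$ be the first letter
of $w$, so that $[S(w)p_j]\in D_l$. By \eqref{vector} we only need to
estimate the distance from this point to $\PP(L_i)$. That distance is
bounded below unless $(l,i)$ is $(1,2)$ or $(2,3)$. We treat the first
case; the second is the same.

Since $E_1=0$, the point $[S(v_1)p_3]$ is $[q_1]$, the only point of
$D_1$ on $\PP(L_2)$. For a nonempty negative word $z$, consider the
family consisting of the compact sets $S(z)D_m$, $1\le m\le n$, and the
points $[S(z)p_m]$ for which $zx_m$ is reduced. Its members are pairwise
disjoint. This is because the projection belonging to the last letter of
$z$ separates them, and each $S_a$ is injective on each $\PP(L_b)$.

Suppose that $(w,j)\ne(v_1,3)$, and let $z$ be the longest common prefix
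of $w$ and $v_1$. Then $[S(w)p_j]$ and $[q_1]$ lie in different members
of the family of $z$. This proves (1). Since $v_1$ has finitely many
prefixes, the points $[S(w)p_j]$ for which $w$ does not begin with $v_1$
lie in a finite union of compact sets missing $[q_1]$. No word of $\SSS$
begins with the blocking word $v_1$, and (2) follows.
\end{proof}

\begin{lemma}\label{model}
The map $\hat\rho_0$ given by $x_i\mapsto R_i$, $y_i\mapsto S_i$ is
dominated on $\SSS$.
\end{lemma}

\begin{proof}
Negative words have already been dealt with. Any other word of $\SSS$ has
the form $w_0x_{i_1}w_1\cdots x_{i_m}w_m$, with $m\ge1$ and each
$w_a\in\SSS$ negative. Its image is the map
\[
v\ \mapsto\ f_{i_m}(S(w_m)v)\,
\prod_{0<a<m}f_{i_a}\bigl(S(w_a)p_{i_{a+1}}\bigr)\cdot S(w_0)p_{i_1}.
\]
This has rank one, so \eqref{D2} holds. Its norm is a product of one
factor for each $w_a$. By \eqref{vector} and Lemma \ref{tangency}(2),
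that factor is comparable to $\|S(w_a)\|$. Cutting the word in two
replaces one factor by two, corresponding to a decomposition
$w_a=w'w''$, and leaves the others unchanged. So \eqref{D1} follows from
the same inequality for negative words.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example} in types $A_2$ and $G_2$]
Keep $s$ fixed, let $t$ vary near $t^0$, and put $d_i=\det A_i$. For
$\tau\ne0$ define $\rho:F_n\to\SL_3(k)$ by
\[
\rho(x_i)=d_i\tau^{-2}R_i+\tau A_i^{-1}\pi_i,
\qquad\text{so that}\qquad
\rho(y_i)=d_i^{-1}\tau^{2}R_i+\tau^{-1}S_i .
\]
The rescaled matrices
\[
\hat\rho(x_i)=d_i^{-1}\tau^2\rho(x_i),\qquad
\hat\rho(y_i)=\tau\rho(y_i)
\]
are analytic in $(\tau,t)$ near $(0,t^0)$, and at that point they equal
$\hat\rho_0$. By Lemmas \ref{model} and \ref{basics}(1), $\rho$ is
dominated on $\SSS$ for all $(\tau,t)$ near $(0,t^0)$ with $\tau\ne0$.

Consider the cyclically reduced word $u$ and its inverse:
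\[
u=x_2\,v_1\,x_3\,x_1\,y_3\,v_2^{-1}\,y_3,\qquad
u^{-1}=x_3\,v_2\,x_3\,y_1\,y_3\,v_1^{-1}\,y_2 .
\]
At $\tau=0$ the trace of either word under $\hat\rho$ is the product of
the numbers $f_i(S(w)p_j)$, over its cyclic subwords $x_iwx_j$ with $w$
negative. The nonempty $w$ that occur are $v_1,y_3,y_3$ for $u$, and
$v_2,y_1y_3,y_2$ for $u^{-1}$. By Lemma \ref{tangency}(1), at $\tau=0$ we
therefore have
\[
\tr\hat\rho(u)=E_1U_1,\qquad \tr\hat\rho(u^{-1})=E_2U_2,
\]
where $U_1$ and $U_2$ do not vanish at $t^0$. So this pair of functions
of $t$ has a nondegenerate zero at $t^0$.

By the implicit function theorem, for each small $\tau\ne0$ there is $t$
near $t^0$ with $\tr\rho(u)=\tr\rho(u^{-1})=0$. The characteristic
polynomial of $\rho(u)$ is then $X^3-1$, and so $\rho(u^3)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{example} and Proposition \ref{dense} give a nonempty open
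set $U$ of dense representations dominated on $\SSS$. Its saturation
$\Omega$ still consists of dense representations, and Proposition
\ref{proper} gives the other two properties.
\end{proof}

\section{Simple geodesics and the Masur domain}

Give $\Sigma$ a hyperbolic metric, and fix a connected double cover
$\Sigma'\to\Sigma$ with deck involution $\iota$. Let $\GG$ be the set of
complete geodesics in $\Sigma'$ whose projections to $\Sigma$ have no
transverse self-intersection. This set is closed, and its members are
simple.

Let $H$ be a handlebody bounded by $\Sigma'$, and $\Delta$ a system of
disks cutting $H$ into a ball, with geodesic boundary. A \emph{wave} is
an essential embedded arc in $\Sigma'$ cut along $\partial\Delta$, with
both ends on the same side of the same disk. The part of Whitehead's
lemma is now played by a lemma of Otal \cite{Ot}, for which see
\cite[Lemma 4.5]{Min}. It says that if a lamination $\mu$ lies in the
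Masur domain of $H$, then $\Delta$ can be chosen so that no wave is
disjoint from $\mu$ or contained in a leaf of $\mu$. The Masur domain is
a nonempty open set of projective measured laminations \cite{Mas}.

\begin{lemma}\label{handlebody}
One can choose $H$ and $\Delta$ so that no geodesic in $\GG$ contains a
wave, and every geodesic in $\GG$ crosses $\partial\Delta$ at uniformly
bounded intervals.
\end{lemma}

\begin{proof}
The group $\Mod(\Sigma')$ acts minimally on projective measured
laminations. So there is a pseudo-Anosov map $\psi$ whose attracting
lamination $\nu$ is not $\iota$-invariant, and a handlebody $H_0$ whose
Masur domain contains the repelling lamination $\mu$ of $\psi$. Let
$\Delta_0$ be given by Otal's lemma. The laminations $\nu$ and $\iota\nu$
are distinct, minimal and filling. Hence each leaf of $\nu$ crosses its
image under $\iota$, and no leaf of $\nu$ is in $\GG$.

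Let $\gamma_i\in\GG$ and $m_i\to\infty$, and let $\gamma$ be a pointed
limit of the geodesic representatives of $\psi^{-m_i}\gamma_i$. We claim
that $\gamma$ does not cross $\mu$. Suppose it does, and work in the
singular flat metric of $\psi$. Then $\psi^{-m_i}\gamma_i$ contains a
segment of bounded length whose $\mu$-measure is bounded below. Under
$\psi^{m_i}$ the $\mu$-measure of this segment tends to infinity, and its
$\nu$-measure tends to zero. So the $\gamma_i$ accumulate on a geodesic
which does not cross $\nu$. Such a geodesic accumulates on all of $\nu$.
As $\GG$ is closed, it then contains the leaves of $\nu$, a
contradiction.

Thus every such limit $\gamma$ is a leaf of $\mu$, or is disjoint from
$\mu$ and asymptotic to it. In either case it crosses $\partial\Delta_0$
and contains no wave. By compactness there are $L$ and $m_0$ such that,
for $m\ge m_0$, each segment of length $L$ of a geodesic in
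$\psi^{-m}\GG$ crosses $\partial\Delta_0$. Waves in these geodesics then
have bounded length, and a sequence of them with $m\to\infty$ would
converge to a wave in a limit geodesic. So there are none when $m$ is
large. For such an $m$, let $(H,\Delta)$ be the image of $(H_0,\Delta_0)$
under $\psi^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Fix a finite symmetric generating set of $\Gamma=\pi_1(\Sigma)$. Consider
the geodesic lines in the Cayley graph which have the same endpoints as a
lift of a geodesic in $\GG$. Let $\LL$ be the set of labels of their
finite segments.

Take $H$ and $\Delta$ from Lemma \ref{handlebody}. Let
$\varphi:\pi_1(\Sigma')\to\pi_1(H)$ be induced by inclusion, and let
$\TT$ be the Cayley tree of $\pi_1(H)$ dual to $\Delta$. The sequence of
disks crossed by a geodesic in $\GG$ is a reduced word, and the crossings
occur at intervals bounded above and below. So paths with labels in $\LL$
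map to uniform quasi-geodesics in $\TT$. By Lemma \ref{induce}, some
representation $\Gamma\to G$ is dominated on $\LL$.

The set of such representations is open by Lemma \ref{basics}. Let
$\Omega$ be its saturation under the mapping class group and conjugation.
The axis of a simple closed curve $c$ stays at a uniformly bounded
distance from a line whose segments have labels in $\LL$. So, as in
Proposition \ref{proper}, $\ell_\rho(c)$ is comparable to the hyperbolic
length of $c$, uniformly over all simple closed curves and over each
compact subset $K$ of $\Omega/G$.

A mapping class which moves $K$ to meet itself therefore multiplies the
lengths of all simple closed curves by at most a fixed factor. Only
finitely many mapping classes send a fixed finite filling family of
simple closed curves to curves of bounded length. Hence the action is
properly discontinuous.
\end{proof}

\section{Further remarks and questions}

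\subsection*{Outside $\Omega$}
The dense representations contain two invariant open sets of opposite
character: $\Omega$, and the redundant set. We do not know what lies
between them. Compact subgroups of $G$ can be open, so a primitive
element can be stably elliptic, and this may allow a third kind of
behavior.

\begin{question}
Is there a nonempty open set of dense representations $F_n\to G$ which
are not redundant, and which send some primitive element into a compact
subgroup?
\end{question}

\subsection*{Surface groups}
Theorem \ref{surface} is less complete than Theorem \ref{main} in two
ways. We have not shown that its open set contains dense representations,
because the proof of Proposition \ref{dense} uses the irreducibility of
$G^n$. We have also not treated types $A_2$ and $G_2$, where our
construction assigns matrices to the generators freely.

\begin{question}
Does $\Mod(\Sigma)$ act properly discontinuously on some nonempty open
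subset of $\Hom(\pi_1(\Sigma),\SL_3(\Q_p))/\SL_3(\Q_p)$?
\end{question}

\subsection*{Other fields}
The constructions of Section \ref{sec:constructions} in $\SL_3(k)$ and
$\SL_2(k)\wr\Z/2$ work equally over $\mathbb F_q((t))$. Our passage from
a relation to density uses $p$-adic Lie theory, and would need a
replacement in positive characteristic.

\end{document}
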